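\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[linktoc=page]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\z}{\mathsf z}
\newcommand{\zp}{\zeta^{\rm pas}}
\newcommand{\za}{\zeta^{\rm act}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{NON-CONSERVATION OF HELICITY FOR WEAK SOLUTIONS TO THE 3D EULER EQUATIONS ABOVE $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
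\maketitle

\noindent{\bf Abstract.} We study weak solutions of the three-dimensional incompressible Euler equations in $C_tH^s_x$ with $s\ge\frac12$, the range in which helicity is classically defined. For every $s<2-\sqrt2\approx0.586$ we construct such a solution whose helicity is not conserved. The proof applies the temporal ``switch functions'' of [Li--Tan, 2024] to small vortex dipoles which are steered around closed loops. The same construction sets a two-dimensional fluid at rest into motion within $C_tH^s_x$ for every $s<\frac23$, and this range is sharp.

\tableofcontents

\section{Introduction And Main Results}

\subsection{Introduction.}
This paper concerns the incompressible Euler equations
\begin{equation}\label{E}
\partial_tu+\dive(u\otimes u)+\nabla\mathsf p=0,\qquad \dive u=0
\end{equation}
on $\T^d=\R^d/\mathbb Z^d$, $d=2,3$. Smooth solutions conserve the energy $\frac12\int|u|^2$. For $d=3$ they also conserve the helicity
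\[
\mathcal H(u)=\int_{\T^3}u\cdot\curl u\,dx,
\]
which measures the linking of vortex lines \cite{Mo}. The form $\mathcal H$ extends continuously to $H^s$ exactly when $s\ge\frac12$.

Both conservation laws hold for sufficiently regular weak solutions. Refining \cite{CET}, Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS} proved that energy is conserved in $L^3_tB^{1/3}_{3,c(\mathbb N)}$, and that helicity is conserved in $L^3_tB^{2/3}_{3,c(\mathbb N)}\cap L_t^\infty H^{1/2}$. Other criteria for helicity are given in \cite{Ch,DR,BT}.

For the energy, the converse direction is well developed. After the examples of Scheffer \cite{Sc} and Shnirelman \cite{Sh}, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} led to non-conservative solutions in $C^{1/3-}$, due to Isett \cite{Is} for $d=3$ and to Giri and Radu \cite{GR} for $d=2$. In the Sobolev scale, Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV} reached $C_tH^s(\T^3)$ for all $s<\frac12$ (see also \cite{NV}), and they describe an obstruction to convex integration at $s=\frac12$. These solutions stop just short of the regularity that defines $\mathcal H$. Giri, Kwon and Novack \cite{GKN} recently introduced a generalized helicity for solutions of lower regularity and showed that it need not be conserved. Theirs is the closest result to ours.

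In two dimensions, Bru\`e, Colombo and Kumar \cite{BCK} obtained non-conservative solutions with vorticity in $L^p$ for some $p$ slightly above $1$. Non-uniqueness is now also known with vorticity in $L^p$ for every finite $p$ \cite{Choi,Co,HQSZ}. In these last examples the vorticity remains a renormalized solution of its transport equation.

To our knowledge, it has remained open whether a weak solution in $L^\infty_tH^{1/2}(\T^3)$ can change its helicity. Theorem \ref{T1} below shows that it can.

\subsection{Switch Functions And Feedback.}
Li and Tan \cite{LT}, building on the temporal intermittency of Cheskidov and Luo \cite{CL1,CL2}, use planar building blocks that are concentrated in both directions and travel fast. The tracks of different blocks must cross. The blocks nevertheless do not interact, because ``switch functions'' turn them on during disjoint time intervals. The degree of temporal concentration is then a free parameter, which is tuned to the norm under consideration. We use both parts of this idea, in Section \ref{S32} and in Section \ref{S52} respectively.

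Our blocks are Lamb--Chaplygin dipoles of variable size, which were brought into this subject in \cite{BCK}. We depart from the earlier schemes in three ways.

First, a block that exchanges momentum with the fluid along a straight track leaves two adjacent vortex sheets of opposite sign. Removing such a wake is too expensive when $s>\frac12$. We keep the size of the momentum essentially fixed and steer the dipole by giving it a small circulation, as in Chaplygin's circular solution \cite{MH}. The dipole runs many times around a closed loop, and its wake has small vorticity in $L^1$.

Second, we do not iterate on a Reynolds stress. Every error is a piece of vorticity, which is observed and then erased by smaller dipoles. The recursion stops at depth $n$, where impulsive forces do the erasing, and these forces vanish weakly as $n\to\infty$. Weakly vanishing impulses go back to \cite{Sh}. Removing a transported scalar through ever smaller scales is the idea of Depauw's example \cite{De}.

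Third, we use the classical ansatz $(u_1,u_2,\vartheta)(t,x_1,x_2)$ of \cite{DM}, whose helicity is $2\int\vartheta\,\curl u$. The regions $\{\vartheta=1\}$ and $\{\vartheta=-1\}$ touch along a Cantor set. We pump circulation through this set, and no dipole ever enters the region where $\vartheta$ varies.

\medskip
\noindent{\bf Notations.} We identify $\R^2$ with $\mathbb C$, so that $x^\perp=ix$, and put $K(x)=ix/(2\pi|x|^2)$. Balls $B(y,r)$ are closed, and $B_r=B(0,r)$. We write $\|\cdot\|_q$ for the $L^q$ norm and $[\cdot]_{\alpha,Z}$ for the H\"older seminorm on $Z$, omitting $Z=\R^2$. Let
\[
\Pi=\operatorname{span}\{1,x_1,x_2,|x|^2\}.
\]
The \emph{moments} of $f$ are the integrals $\int\varpi f$ with $\varpi\in\Pi$. An \emph{atom} of a ball is a bounded function supported in that ball whose moments vanish. For a bounded set $Z$ of positive measure, $\cP_Zf$ is the element of $1_Z\Pi$ with the same moments as $f$. With $s$ and $\alpha$ fixed in Section \ref{S21}, we put
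\begin{gather*}
\|f\|_\cX^2=\iint\frac{f(x)f(y)}{|x-y|^{2s}}\,dx\,dy=c_s\|f\|^2_{\dot H^{s-1}},\\
\|f\|_*=\sup_{[\phi]_\alpha\le1}\int f\phi,\qquad \|f\|_{**}=\sup_{\|\nabla^2\phi\|_\infty\le1}\int f\phi .
\end{gather*}
The norm $\|\cdot\|_*$ is used for mean-free functions, and $\|\cdot\|_{**}$ for atoms. The elementary bounds of Lemma \ref{A1} are used throughout.

\subsection{Main Results.}
\begin{Definition}
(Weak solution) A field $u\in C([0,T];L^2(\T^d))$ is a weak solution of \eqref{E} if it is divergence-free and
\[
\int_0^T\!\!\int_{\T^d}u\cdot\partial_t\varphi+u\otimes u:\nabla\varphi\,dx\,dt=0
\]
for every divergence-free $\varphi\in C_c^\infty((0,T)\times\T^d)$.
\end{Definition}

\begin{Theorem}\label{T1}
(Non-conservation of helicity) Let $\frac12\le s<2-\sqrt2$. There is a weak solution $\mathbf u\in C([0,1];H^s(\T^3))$ of \eqref{E} such that
\[
\mathcal H(\mathbf u(0))=0,\qquad \mathcal H(\mathbf u(1))>0 .
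\]
\end{Theorem}

The planar construction behind it also gives the following statement.

\begin{Theorem}\label{T2}
(Non-uniqueness in 2D) Let $s<\frac23$, and let $u_0$ be a divergence-free, mean-free field on $\T^2$ with bounded vorticity, for instance $u_0=0$. There is a weak solution $u\in C([0,1];H^s(\T^2))$ of \eqref{E} with $u(0)=u_0$ whose energy is not constant.
\end{Theorem}

\subsection{Comments On Main Results.}
{\bf (1) The helicity is the classical one.} In Theorem \ref{T1}, the Fourier series of $\mathcal H(\mathbf u(t))$ converges absolutely for every $t$, and its sum is continuous in $t$. No regularization has to be chosen.

\smallskip\noindent
{\bf (2) Sharpness in two dimensions.} Since $H^{2/3}(\T^2)\subset B^{1/3}_{3,2}$, the criterion of \cite{CCFS}, whose proof does not depend on the dimension, gives energy conservation in $C_tH^{2/3}(\T^2)$. Hence $u=0$ is the only solution in $C_tH^s(\T^2)$ with zero datum if and only if $s\ge\frac23$.

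\smallskip\noindent
{\bf (3) What remains open.} The number $2-\sqrt2$ comes from our requirement that $\vartheta$ be carried by a bi-Lipschitz map, and we do not claim that it is optimal. We do not decide whether the Besov exponent $\frac23$ in the helicity criterion of \cite{CCFS} is sharp. No energy inequality is asserted for our solutions.

\section{Main Iteration And Cleaning Procedure}

\subsection{Main Iteration.}\label{S21}
Fix
\[
\tfrac12\le s<\tfrac23,\qquad 0<\gamma<\gamma_s:=\frac12-\frac{s}{4-4s}.
\]
Taking $\beta$ slightly larger than $\frac1{4-4s}$, we can fix $\beta\in(\frac12,\frac34)$ and $0<\eta\le\gamma/10$ with
\begin{equation}\label{par}
\gamma+2\eta\le\tfrac12-\beta s,\qquad 2\beta(1-s)\ge\tfrac12+6\eta .
\end{equation}
Put $\alpha=1-\eta$. All constants may depend on these exponents. Until Section \ref{S5} we work on $\R^2$.

An \emph{input} is a bounded measurable divergence-free field $u(t,x)$ that is log-Lipschitz in $x$, uniformly in $t$. It has a unique, measure-preserving flow. A function is \emph{passive} if it is transported by this flow. In the end $u$ will be the velocity of the whole fluid, but for now it is arbitrary.

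\begin{Definition}
(Task and procedure) A task of radius $\ell$, duration $T$ and size $S$, issued at $(t_0,x_0)$, is an atom $\zeta_0$ of $B(x_0,\ell)$ with
\begin{equation}\label{task}
\|\zeta_0\|_1\le S\ell^2/T,\qquad \|\zeta_0\|_\infty\le S^\eta/T .
\end{equation}
A procedure for it assigns to each input a function $\zeta(t)$, $t_0\le t\le t_0+T$, with $\zeta(t_0-)=\zeta_0$, such that:

(i) $\zeta$ is right-continuous, and passive except for jumps at times in $[t_0,t_0+T)$. The jumps are atoms and are called kicks. Their number is bounded independently of $u$.

(ii) $\zeta|_{[t_0,t]}$ depends only on $u|_{[t_0,t)}$.
\end{Definition}

The \emph{ambient field} of a procedure is $v=u-K*\zeta$. Its \emph{center} is the solution of $\dot c=v(t,c)$, $c(t_0)=x_0$. Each procedure comes with a compact set $\mathcal O\ni0$, and its \emph{workspace} is $c(t)+\ell\mathcal O$. The input is \emph{admissible} at time $t$ if
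\begin{equation}\label{adm}
[v(t)]_{\alpha,\,c(t)+\ell\mathcal O}\le S^\eta\ell^\eta/T .
\end{equation}
Let $t_*\le t_0+T$ be the largest time such that \eqref{adm} holds on $[t_0,t_*)$. \emph{A procedure makes no kick after $t_*$, and all assertions about it refer to times $t\le t_*$.}

The change of variables $x\mapsto(x-c(t))/\ell$, $t\mapsto(t-t_0)/T$, $\zeta\mapsto T\zeta$, $u\mapsto T(u-\dot c)/\ell$ respects these notions. It reduces a task to the \emph{normalized} case $\ell=T=1$, $t_0=0$, $c\equiv0$, in which $v(t,0)=0$.

Given constants $C_1\ge1$ and $S_0\le1$, let $(\mathrm E_n)$ be the following statement. Every task of size $S\le S_0$ has a procedure with $\mathcal O=B_{20}$ such that $\zeta(t)$ is supported in the workspace and
\begin{align}
\|\zeta(t)\|_*&\le C_1S\,\ell^{2+\alpha}/T,\label{Ea}\\
\|\zeta(t)\|_\cX&\le S^\gamma\ell^{2-s}/T,\label{Eb}\\
\textstyle\sum_{\text{kicks }g}\|g\|_{**}&\le2^{-n}S\,\ell^4/T,\label{Ec}\\
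\|\zeta(t_0+T)\|_\infty&\le S^{1+\eta/2}/T.\label{Ed}
\end{align}
The number of kicks is bounded in terms of $n$ and a positive lower bound for $S$. We call the sum in \eqref{Ec} the \emph{cost} of the kicks.

\begin{Lemma}\label{It}
(Iteration lemma) There are $C_1$ and $S_0$ such that $(\mathrm E_n)$ holds for all $n\ge0$.
\end{Lemma}

The statement $(\mathrm E_0)$ follows from the single kick $-\zeta_0$ at time $t_0$. The step from $n$ to $n+1$ occupies Sections \ref{S3} and \ref{S4}.

\begin{Remark}\label{boot}
To build a procedure, we repeatedly write the current $\zeta$ as a sum, issue some summands as tasks to subordinate procedures with the same input, and leave the others passive. Such a splitting is not a kick. A subordinate procedure with output $\zeta'$ has ambient field $v+K*(\zeta-\zeta')$.

When checking \eqref{adm}, we may use the support and $\|\cdot\|_*$ bounds of all running procedures. Indeed, these bounds hold at the first time $t_*$ of any of them, including the kicks made at that time. Supports and $\|\cdot\|_*$ vary continuously between kicks, and we always obtain \eqref{adm} with room to spare. So admissibility persists beyond that time.
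\end{Remark}

\subsection{Cleaning Procedure.}
At the price of a constant, $(\mathrm E_n)$ improves itself in three respects. The size may exceed $S_0$, the workspace may be a thin neighborhood of the task, and a given passive function $b$ can be kept from being scattered. Put
\[
\Phi(m)=m^\gamma+S_0^{\gamma-\frac12}m^{\frac12},
\]
so that $\Phi(m)\le2m^\gamma$ for $m\le S_0$.

\begin{Lemma}\label{Cl}
(Cleaning lemma) Let $0<r\le1$ and assume $(\mathrm E_n)$. There are $C_2$ and $m_*>0$, depending on $r$ and $C_1$ but not on $n$ or $S_0$, with the following property. Let $G$ be compact and star-shaped about $0$, with $B_r\subset G\subset B_1$. Let $\zeta_0$ be a normalized task of size $m\le m_*$ supported in $G$. Let $b$ be passive, with $\supp b(0)\subset B_{r/4}$ and $\|b\|_\infty\le m^\eta$. Then there is a procedure with $\mathcal O=G+B_r$ such that $\zeta(t)$ and $b(t)$ are supported in $\mathcal O$,
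\begin{equation}\label{Cl1}
\|\zeta(t)\|_*\le C_2m,\qquad\|\zeta(t)\|_\cX\le C_2\Phi(m),\qquad\sum_{\text{kicks}}\|g\|_{**}\le C_22^{-n}m,
\end{equation}
and at the final time
\begin{equation}\label{Cl2}
\supp(\zeta+b)\subset B_{r/2},\qquad\|\zeta\|_1\le C_2m^{1+\eta/2},\qquad\|\zeta\|_\infty\le\|b\|_\infty+C_2m^{1+\eta/2}.
\end{equation}
\end{Lemma}

For general tasks these bounds scale as in \eqref{task} and \eqref{Ea}--\eqref{Ed}. Unless stated otherwise, we use the lemma with $r=1$, $G=B_1$ and $b=0$.

\medskip
\pf We work in rounds $k=0,\dots,n-1$. Put
\begin{gather*}
\ell_k=2^{-k}r/1000,\qquad G_k=G+B_{(1-2^{-k})r/2},\qquad r_k=(3-2^{-k})r/8,\\
m_0=m,\qquad m_{k+1}=A^{k+1}m_k^{1+\eta/2},\qquad\tau_k=(m_k/m)^{2\eta}.
\end{gather*}
The letter $H$ denotes quantities bounded by $C^{k+1}$, with $C$ independent of $A,k,m,n,S_0$. The constant $A$ is fixed below, and $m_*$ after it. For small $m_*$, induction gives $m_{k+1}\le m_k^{1+\eta/4}$, hence $m_k/m\le m^{k\eta/4}$. So for each of the finitely many exponents $c>0$ that occur, $H(m_k/m)^c$ is bounded and $Hm_k^c$ is as small as we wish, uniformly in $k$. Note also that $\tau_k^{1-\eta}m^\eta\le m_k^\eta$.

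At the start of round $k$ we require $\supp b\subset G_k$ and a decomposition $\zeta+b=\xi_k+b_k$ such that
\begin{itemize}
\item $\xi_k$ is an atom supported in $G_k$, with $\|\xi_k\|_1\le m_k$ and $\|\xi_k\|_\infty\le4^km^\eta$;
\item $b_k=1_{Z_k}b+d_k$, with $Z_k\cup\supp d_k\subset B_{r_k}$ and $\|1_{Z_k^c}b\|_1+\|d_k\|_\infty\le m_1+\dots+m_k$.
\end{itemize}
For $k=0$ take $\xi_0=\zeta_0$ and $b_0=b$.

\emph{The schedule.} By Lemma \ref{A2}, $\xi_k$ is a sum of at most $H$ atoms $a_i$ of balls $B(y_i,\ell_k/2)$, with $y_i\in G_k$ and $\sum|a_i|\le|\xi_k|+Hm_k$. Divide each $a_i$ into $R_k=\lceil(m_k/S_0)^{1/2}\rceil$ equal parts. The parts are treated one after another and are passive while they wait. When the turn of a part comes, split it as $a'+a''$ by Lemma \ref{A3}. Leave $a''$ passive, and apply $(\mathrm E_n)$ to $a'$ with center $y_i$, radius $\ell_k$, and duration and size
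\[
T_k=\frac{\tau_k}{A_0^{k+1}R_k},\qquad S^{(k)}=\frac{m_k\tau_k}{R_k^2}\le S_0 .
\]
Its final value becomes passive. If the constant $A_0$ is large, the round lasts at most $2^{-k-2}\tau_k$.

Write $\zeta=\zp+\za$, where $\za$ is the output of the running procedure. We claim that throughout the round all supports lie in $G_k+B_{25\ell_k}\subset G_{k+1}$, and
\begin{equation}\label{Cl3}
\|\zp\|_\infty,\ \|a'\|_\infty\le(4^k+3)m^\eta,\qquad\|a'\|_1\le(\|a_i\|_1+m_k)/R_k .
\end{equation}
As long as this holds, $v'=v+K*\zp$ satisfies $|v'|+[v']_{\alpha,\mathcal O}\le C4^km^\eta$ on $\mathcal O$. On the other hand,
\[
S^{(k)}/T_k=A_0^{k+1}m_k/R_k,\qquad (S^{(k)})^\eta/T_k\ge A_0^{k+1}m^\eta .
\]
Thus \eqref{task} and \eqref{adm} hold for the subordinate tasks once $A_0$ is large. We fix $A_0$ and allow $H$ to depend on it.

\emph{Proof of the claim.} During the round, $v'$ displaces points by at most $Hm_k^\eta\le\ell_k$. So $\za$ is supported in $G_k+B_{21\ell_k}$. By \eqref{Ea}, $|K*\za|\le Hm_k$ outside $G_k+B_{22\ell_k}$, which proves the claim on supports. Also $\|K*\za\|_{L^1(B_2)}\le Hm_k$. Each waiting part $a$ therefore satisfies
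\[
\iint|a||u|\,dx\,dt\le H\tau_k\big(m^\eta\|a\|_1+m_k\|a\|_\infty\big)\le Hm_k^{1+\eta}/R_k .
\]
Lemma \ref{A3} gives $\|a''\|_1\le Hm_k^{1+\eta}/R_k$ and $|a'|+|a''|\le|a|+Hm_k^{1+\eta}/R_k$. By \eqref{Ed}, each final value is at most $Hm_k^{1+\eta/2}/R_k$. There are at most $HR_k$ parts, and $\|b_k-b\|_\infty\le2m^\eta$. This proves \eqref{Cl3}.

\emph{The end of the round.} Let $\xi'$ be the sum of all the $a''$ and all the final values. Then $\|\xi'\|_1\le Hm_k^{1+\eta/2}$. A particle that starts in $B_{r_k}$ and ends outside $B:=B_{r_{k+1}}$ has $\int|K*\za|\,dt\ge\ell_k$ along its path. By Chebyshev's inequality these particles have measure at most $H\tau_km_k$. They carry at most $Hm_k^{1+\eta}$ of the $L^1$ norms of $b_k$ and $b$. With $b_k$ transported to the present time, set
\[
f=\xi'+1_{B^c}b_k,\qquad\xi_{k+1}=f-\cP_{B_{r/4}}f,\qquad b_{k+1}=1_Bb_k+\cP_{B_{r/4}}f .
\]
Since $\|f\|_1\le Hm_k^{1+\eta/2}$, the requirements for round $k+1$ hold if $A$ is large.

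\emph{Conclusion.} The rounds end before time $\frac12$. We then make the kick $-\xi_n$, whose cost is at most $Cm_n\le C2^{-n}m$. Afterwards $\zeta=b_n-b$ is passive and $|u|\le Cm^\eta$ on $\mathcal O$. This gives \eqref{Cl2}.

In round $k$ we have $\|\zeta\|_*\le Cm_1+Hm_k$, and the kicks cost at most $H2^{-n}m_k$. Moreover $\|\zp\|_\cX\le Cm^{1/2}$, and by \eqref{Eb}
\[
\|\za\|_\cX\le H\tau_k^{-1}m_k^\gamma R_k^{1-2\gamma}\le H\tau_k^{-1}\Phi(m_k)\le H(m_k/m)^{\gamma-2\eta}\Phi(m).
\]
This proves \eqref{Cl1}.\eop

\section{Constructions Of Vorticity Perturbations}\label{S3}
Assume $(\mathrm E_n)$, and let $\zeta_0$ be a normalized task of size $S\le S_0$. On the time interval $[0,\frac14]$ we lay down wakes that cancel $\zeta_0$ in a weak sense.

The constants are chosen in the following order. First comes an absolute constant $C_1$, then $C_2$ and $m_*$ for $r=1$, then a large $\sigma$ and a small $\theta$. We put $\delta=\theta\sigma^{-3}$ and take the loops $\z_1,\dots,\z_J$ of the Geometric Lemma \ref{Geo} for this $\delta$. The number $S_0$ comes last. In this section and the next, $C$ is independent of $\sigma,\theta$ and the loops, while the constants in $\lesssim$ and $O(\cdot)$ may depend on them. None depends on $S,S_0$ or $n$. We write $x\ll y$ if $x/y\to0$ uniformly as $S\to0$.

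The dipoles have smallest radius $\epsilon$, largest radius $\bar\rho$, momentum $P$ and top speed $U$, where
\[
\epsilon=S^\beta,\qquad\bar\rho=S^\eta,\qquad P=S^{\frac12-\eta}\epsilon,\qquad U=\frac P{2\pi\epsilon^2}\gg1 .
\]
By \eqref{par}, for $\epsilon\le\rho\le\bar\rho$,
\begin{equation}\label{sc}
S^2\le P\le P\rho^{1-2s}\le S^{1+5\eta},\qquad P\rho^{-1-s}\le S^{\gamma+\eta},\qquad S^\eta\rho^{-\eta}\le S^{\eta/4}.
\end{equation}

\subsection{Spatial Building Blocks.}
Let $j_1$ be the first positive zero of the Bessel function $J_1$. Put $\mathsf L(y)=c\,J_1(j_1|y|)\frac y{|y|}1_{B_1}(y)$, with $c$ chosen so that $\int y\otimes\mathsf L=\mathrm{Id}$. This function is Lipschitz. The Lamb--Chaplygin dipole with center $X$, first moment $M$ and radius $\rho$, and its velocity of translation, are
\[
D^1[M]=\rho^{-3}M\cdot\mathsf L\Big(\frac{x-X}\rho\Big),\qquad V=-\frac{iM}{2\pi\rho^2}.
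\]
We use the following classical facts \cite{MH,BCK}. One has $(K*D^1-V)\cdot\nabla D^1=0$. The field $K*D^1-V$ is tangent to $\partial B(X,\rho)$. Outside this ball, $|K*D^1|=|V|\rho^2|x-X|^{-2}$.

Let $\psi_\rho$ be the continuous radial function of integral one that is constant on $B_\rho$, zero outside $B_{\rho+\rho^2}$, and affine in $|x|$ in between. Put $I(\rho)=\int|x|^2\psi_\rho$, so that $|I'|\le C\rho$. Our building block is
\[
D=D[X,M,\Gamma,\rho]=D^1[M]+D^0,\qquad D^0=\Gamma\psi_\rho(\cdot-X).
\]
Its integrals against $1$, $x-X$ and $|x-X|^2$ are $\Gamma$, $M$ and $\Gamma I(\rho)$.

\begin{Lemma}\label{Dip}
(Estimates of steered dipoles) Let $|M|+|\Gamma|\lesssim P\le\rho\le1$. Then, for $j=0,1$,
\[
\|\nabla^jD\|_1\lesssim P\rho^{-1-j},\qquad\|\nabla^jD\|_\infty\lesssim P\rho^{-3-j}.
\]
If $\Gamma$ is constant, $\dot X=V+y$ and $\dot M=-\Gamma V+f$, then for every field $w$
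\[
\|\partial_tD+(w+K*D)\cdot\nabla D\|_1\lesssim\frac P\rho\Big(1+\frac{|\dot\rho|+\sup_{B(X,2\rho)}|w-y|}\rho+\frac{|f|}P\Big).
\]
\end{Lemma}

\pf The first bounds follow from the definitions, as does $\|\partial_\rho D\|_1\lesssim P\rho^{-2}$. On $B(X,\rho)$ we have $K*D^0=i\Omega(x-X)$, where
\[
\Omega=\tfrac12\Gamma\psi_\rho(0)=\frac{\Gamma}{2\pi\rho^2}(1+O(\rho)).
\]
Hence $(K*D^0)\cdot\nabla D=-D^1[i\Omega M]$, and the expression to be estimated equals
\[
(w-y)\cdot\nabla D+\dot\rho\,\partial_\rho D+D^1[\dot M-i\Omega M]+(K*D^1-V)\cdot\nabla D^0 .
\]
Here $|\dot M-i\Omega M|\lesssim|f|+P^2/\rho$. The radial component of $K*D^1-V$ vanishes on $\partial B(X,\rho)$, so it is $O(P\rho^{-3}\cdot\rho^2)$ on $\supp\nabla D^0$. Since $\|\nabla D^0\|_1\lesssim P/\rho\le1$, the lemma follows.\eop

\subsection{Temporal Building Blocks.}\label{S32}
Let $c_1,\dots,c_J\ge0$ be the coefficients given by Lemma \ref{Geo} for $\zeta_0$. The $k$-th dipole makes $L_k=\lfloor c_k/P\rfloor\lesssim S/P$ laps of the loop $\z_k$, whose length we call $\mathsf l_k$. Loops with $L_k=0$ are skipped. At speed $U$ these laps take the time $L_k\mathsf l_k/U\lesssim S^{2\eta}$.

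Let $g_{(k)}$ rise linearly from $0$ to $1$ in time $\frac1{12J}$, equal $1$ for time $L_k\mathsf l_k/U$, and fall linearly to $0$ in time $\frac1{12J}$. We shift these switch functions so that their supports are disjoint subsets of $[0,\frac14]$. The $k$-th \emph{flight} occupies $\supp g_{(k)}$, and its dipole has radius
\[
\rho(t)=\bar\rho\,(\epsilon/\bar\rho)^{g_{(k)}(t)},\qquad|\dot\rho|\lesssim\rho|\log S| .
\]
Thus the loops may cross, but only one of these dipoles exists at any time. We call the interval $\{g_{(k)}=1\}$ the \emph{cruise}.

Fix one flight and drop the index $k$. Let $\z(\varsigma)$ run through the loop for $0\le\varsigma\le L\mathsf l$, and through its osculating circle at $\z(0)$ for all other $\varsigma$, always by arclength. Its curvature $\kappa$, defined by $\z''=i\kappa\z'$, is smooth, and constant outside $[0,L\mathsf l]$. Define $\varsigma(t)$ by $\dot\varsigma=P/(2\pi\rho^2)$, with $\varsigma=0$ at the start of the cruise.

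Divide each of the three phases into steps $[t_j,t_{j+1}]$ of length $h_j$, with
\[
\tfrac12\rho_j^{2-s}\le h_j\le2\rho_j^{2-s},\qquad\rho_j=\rho(t_j).
\]
In the cruise we take steps of equal length $h$. This is possible because $Uh\ll\epsilon$ by \eqref{sc}. On each step $\rho/\rho_j\to1$ as $S\to0$. Finally put
\[
\Gamma_j=P\kappa(\varsigma(t_j)),\qquad e_j=S^{-\eta}P\rho_j^{1-s}.
\]

\subsection{Vorticity Perturbations.}
During a flight we write $\zeta=\zp+\Xi$. The passive part $\zp$ contains the transported $\zeta_0$ and everything left behind so far. At time $t_j$,
\[
\Xi=D_j+E_j,\qquad D_j=D[X(t_j),M(t_j),\Gamma_j,\rho_j],
\]
where $E_j$ is an atom of $B(X(t_j),10\rho_j)$. We maintain the bounds
\begin{gather}
\|E_j\|_1\le e_j,\qquad\|E_j\|_\infty\le S^{-\eta}P\rho_j^{-3},\label{I1}\\
|X-\z(\varsigma)|+|M/P-i\z'(\varsigma)|\le S^{\eta/8},\label{I2}\\
\supp\zp\subset B_5,\qquad\|\zp\|_\infty\le2S^\eta .\label{I3}
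\end{gather}
To start, take $X=\z(\varsigma)$, $M=iP\z'(\varsigma)$ and $E_0=0$, and add $-D_0$ to $\zp$. At the end of the flight, $\Xi$ is added to $\zp$. Both additions happen at $\rho=\bar\rho$, so they are $O(S^{-4\eta}P)=O(S^{1+\eta})$ in $L^\infty$. One step consists of the following three operations.

\medskip\noindent{\bf Correction.}
On $[t_j,t_{j+1}]$ let $\widetilde D$ be the passive evolution of $D_j$. Apply Lemma \ref{Cl} to $E_j$, with $b=\widetilde D$, radius $10\rho_j$, duration $h_j$ and size
\[
m_j=S^{-\eta}P\rho_j^{1-2s}\in[S^2,S^{1+4\eta}].
\]
Call the output $E$, and put $\Xi=\widetilde D+E$.

We check the hypotheses. The $L^1$ bound in \eqref{task} follows from \eqref{I1}. The $L^\infty$ bounds for $E_j$ and $b$ follow from $S^{-\eta}P\rho_j^{-3}h_j\le2S^\gamma\ll m_j^\eta$. By \eqref{I3}, the field $v'=v+K*\zp$ and its $\alpha$-seminorm are $O(S^\eta)$ on $B_{20}$. The ambient field of $E$ is $v'+K*\widetilde D$, and
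\[
h_j\rho_j^{-\eta}\,[v'+K*\widetilde D]_{\alpha,B_{20}}\lesssim S^\eta\bar\rho^{\,2-s-\eta}+S^\gamma\ll S^{2\eta}\le m_j^\eta .
\]
The center moves by $O((S^\eta+P\rho_j^{-2})h_j)\ll\rho_j$. So the lemma applies and gives
\begin{equation}\label{Ew}
\|E\|_*\lesssim e_j\rho_j^\alpha\le P\rho_j^{-\eta},\qquad\|E\|_\cX\lesssim m_j^\gamma\ll S^\gamma,\qquad\sum_{\text{kicks}}\|g\|_{**}\lesssim2^{-n}m_jh_j .
\end{equation}

\noindent{\bf Modulation.}
On the same step put $M=\int(x-X)\Xi$ and
\[
f_1=\int\big(v'-v'(X)\big)\Xi,\qquad f_2=\int(x-X)\cdot\big(v'-v'(X)\big)\Xi .
\]
Define $X(t)$ by
\begin{equation}\label{ode}
\dot X=V+v'(X)+\lambda M,\qquad\lambda=|M|^{-2}\Big(f_2-\tfrac12\Gamma_j\tfrac d{dt}I(\rho)\Big).
\end{equation}
The right side is log-Lipschitz in $X$ where $M\ne0$. Neither the kicks nor the field $K*\Xi$ change the moments of $\Xi$, by Lemma \ref{A1}(iv). Since $\int\Xi=\Gamma_j$ and $V\cdot M=0$, we obtain
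\begin{equation}\label{ode2}
\dot M=-\Gamma_jV+f,\quad f=f_1-\Gamma_j\lambda M,\qquad\frac d{dt}\int|x-X|^2\Xi=\Gamma_j\frac d{dt}I(\rho).
\end{equation}
While $\frac12P\le|M|\le2P$ and $|X-X(t_j)|\le\rho_j$, the bounds \eqref{sc}, \eqref{Ew} and $\|\widetilde D\|_1\lesssim P/\rho$ give $|f_1|+|f_2|/\rho\lesssim S^{\eta/4}P$. Hence
\begin{equation}\label{mod}
|\lambda M|\lesssim\rho|\log S|,\qquad|f|\lesssim S^{\eta/4}P .
\end{equation}
In particular $|X-X(t_j)|\ll\rho_j$ and $|M-M(t_j)|\ll P$, so the solution exists on the whole step. By \eqref{ode2}, the dipole $D(t)=D[X,M,\Gamma_j,\rho]$ has the same moments as $\Xi(t)$. We put $F=\widetilde D-D$, so that $\Xi=D+F+E$.

\medskip\noindent{\bf Deposit.}
Outside the cruise $\Gamma_{j+1}=\Gamma_j$, and we put $W_{j+1}=0$. In the cruise, the surplus circulation is left in the fluid just ahead of the dipole. Call a particle $Y$ \emph{calm} at time $t$ if
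\[
\int\big(1_{B_{20}}|K*(F+E)|\big)(t',Y(t'))\,dt'\le\epsilon,
\]
where the integral runs from the start of the cruise to $t$. At time $t_{j+1}$ let $Z$ be the set of calm particles in $B(X+8\epsilon\z'(\varsigma),\epsilon)$, and put
\[
W_{j+1}=(\Gamma_j-\Gamma_{j+1})\,\cP_Z\big[\psi_\epsilon(\cdot-X)\big].
\]
We transfer $W_{j+1}$ from $\Xi$ to $\zp$. What remains is $D_{j+1}+E_{j+1}$, where
\begin{equation}\label{En}
E_{j+1}=(F+E)(t_{j+1})+(\Gamma_j-\Gamma_{j+1})\psi_{\rho_{j+1}}(\cdot-X)-W_{j+1}
\end{equation}
has vanishing moments.

\subsection{Inductive Estimates For Vorticity Perturbations.}
\begin{Lemma}
If $S_0$ is small, the deposits are well defined and \eqref{I1}--\eqref{I3} hold throughout all flights.
\end{Lemma}

\pf Assume the bounds up to time $t_j$. We prove them up to $t_{j+1}$.

\emph{Step 1: the path.} Write $M=iP\mathsf a\z'(\varsigma)$ and $X=\mathsf a\z(\varsigma)+\mathsf b$ with $\mathsf a(t),\mathsf b(t)\in\mathbb C$. Initially $\mathsf a=1$ and $\mathsf b=0$. Equations \eqref{ode} and \eqref{ode2} become
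\[
\dot{\mathsf a}=i\dot\varsigma\big(\kappa(\varsigma(t_j))-\kappa(\varsigma)\big)\mathsf a+\frac f{iP\z'},\qquad\dot{\mathsf b}=-\dot{\mathsf a}\z+v'(X)+\lambda M .
\]
The first term vanishes outside the cruise. In the cruise it is $O(U^2h)$, and $U^2h\le U\epsilon\le S^{1/2-\eta}$. By \eqref{mod}, $|\dot{\mathsf a}|+|\dot{\mathsf b}|\lesssim S^{\eta/4}$. Integration from the start of the flight gives \eqref{I2}.

\emph{Step 2: the shape.} We have $F(t_j)=0$ and
\[
\partial_tF+u\cdot\nabla F=-\big[\partial_tD+(v'+K*D)\cdot\nabla D\big]-\big(K*(F+E)\big)\cdot\nabla D .
\]
The function $F$ is mean-free and supported in $B(X,21\rho_j)$. By \eqref{Ew},
\[
\|K*(F+E)\|_{L^1(B(X,2\rho))}\lesssim\rho(\|F\|_1+e_j).
\]
Lemma \ref{Dip} and \eqref{mod} now give
\[
\frac d{dt}\|F\|_1\lesssim\frac P\rho|\log S|+\frac P{\rho^3}\big(\|F\|_1+e_j\big).
\]
Since $P\rho^{-3}h_j\lesssim S^\gamma$, it follows that
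\begin{equation}\label{Fw}
\|F\|_1\lesssim(S^\eta|\log S|+S^\gamma)e_j\ll e_j,\qquad\|F+E\|_*\lesssim e_j\rho_j^\alpha .
\end{equation}

\emph{Step 3: the new error.} By \eqref{Fw} and Chebyshev's inequality, the particles that are not calm have measure
\[
\lesssim\epsilon^{-1}\cdot S^{-\eta}P\epsilon^{1-s}\epsilon^\alpha\le S^{\gamma-\eta}\epsilon^2\ll\epsilon^2 .
\]
So $Z$ fills at least half of its ball. Lemma \ref{A1}(v) gives, with absolute constants,
\begin{equation}\label{W}
\|W_{j+1}\|_1\le\pi\epsilon^2\|W_{j+1}\|_\infty\le C|\Gamma_j-\Gamma_{j+1}| .
\end{equation}
Here $|\Gamma_j-\Gamma_{j+1}|\lesssim PUh\ll e_j$. By \eqref{Cl2}, at time $t_{j+1}$ the sum $\widetilde D+E$ is supported in $B(X,6\rho_j)$, and $\|E\|_1\ll e_j$, $\|E\|_\infty\lesssim P\rho_j^{-3}$. Inserting these facts and \eqref{Fw} into \eqref{En}, we see that $E_{j+1}$ is an atom of $B(X,10\rho_{j+1})$ satisfying \eqref{I1}.

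\emph{Step 4: the wake.} All summands of $\zp$ are created in $B_4$, and $|u|\lesssim S^\eta$ on $B_5\setminus B_4$. So they stay in $B_5$. It remains to show that no particle receives too many deposits.

Divide the cruise into $O(L)$ blocks of consecutive steps, on each of which $\z'$ stays within $\frac1{10}$ of a fixed unit vector $\mathsf e$. Suppose that a particle $Y$ receives $N$ deposits in one block, and put $d=(Y-X)\cdot\mathsf e$. The particle is calm at the last of these deposits. At each deposit $6\epsilon\le d\le9\epsilon$. During the step that follows any deposit but the last, $d$ changes by at most $O(Uh)+\epsilon<2\epsilon$. So, between its first and last deposits, the particle spends a time at least $(N-1)h$ in the slab $4\epsilon<d<11\epsilon$.

In this slab $|K*D|\le U/8$, while $\dot X\cdot\mathsf e\ge\frac34U$ and $|v'|\ll U$. Hence $\dot d\le-\frac U2+|K*(F+E)|(Y)$ there. Integrating the derivative of $\min\{\max\{d,4\epsilon\},11\epsilon\}$, we obtain
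\[
\tfrac U2(N-1)h\le7\epsilon+\epsilon .
\]
Thus $N\lesssim\epsilon/(Uh)$. By \eqref{W}, the total deposit on one particle is
\[
\lesssim L\cdot\frac\epsilon{Uh}\cdot\frac{PUh}{\epsilon^2}\lesssim\frac S\epsilon\le S^{1/4}\ll S^\eta .
\]
There are at most $J$ flights, and $\|\zeta_0\|_\infty\le S^\eta$. This proves \eqref{I3}.\eop

\begin{Lemma}\label{Out}
(Effect of the flights) There is an absolute constant $C_3$ such that the following holds for small $S_0$. On $[0,\frac14]$ we have
\[
\supp\zeta\subset B_5,\qquad\|\zeta\|_*\le C_3S,\qquad\|\zeta\|_\cX\le S^\gamma,\qquad\sum_{\text{kicks}}\|g\|_{**}\le\tfrac162^{-n}S .
\]
At time $\frac14$ the flights leave a function $\xi$ with
\begin{equation}\label{xi}
\|\xi\|_1\le C_3S,\qquad\|\xi\|_\infty\le2S^\eta,\qquad\Big|\int\xi\phi\Big|\le2\delta S\|\nabla\phi\|_\infty\quad\text{for all Lipschitz }\phi .
\end{equation}
\end{Lemma}

\pf By \eqref{W} and Lemma \ref{Geo}, the deposits have total $L^1$ norm at most
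\[
C\sum_kL_kP\int_0^{\mathsf l_k}|\kappa_k'|\le CC_*S .
\]
So $\|\zp\|_1$ is at most an absolute constant times $S$. In the decomposition $\zeta=(\zp+D^0)+D^1+(F+E)$ all three terms are mean-free. We have $\|D^0\|_1\ll S$, and the last two terms are $O(P\rho^{-\eta})\ll S$ in $\|\cdot\|_*$. This gives the bounds with $C_3$.

By Lemma \ref{A1}(iii), $\|\zp\|_\cX\lesssim S^{1/2}$ and $\|\widetilde D\|_\cX\lesssim P\rho^{-1-s}\ll S^\gamma$. Together with \eqref{Ew} and $\sum h_j\le1$, this bounds $\|\zeta\|_\cX$ and the cost.

For the last assertion we may assume $\phi(0)=0$ and $\|\nabla\phi\|_\infty=1$. By \eqref{I2} and \eqref{W}, the deposits of the $k$-th flight, each taken at its time of creation, satisfy
\[
\sum_j\int W_j\phi=-L_kP\int_0^{\mathsf l_k}\kappa_k'\,\phi(\z_k)+O(S^{1+\eta/8}).
\]
Here $|L_kP-c_k|\le P\ll S$. Between additions,
\[
\Big|\frac d{dt}\int\zp\phi\Big|\le\int|\zp||v+K*\zeta|\lesssim S^\eta\|\zp\|_1+\|\zp\|_\infty\|\zeta\|_*\lesssim S^{1+\eta}.
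\]
Hence $\int\xi\phi=\int\zeta_0\phi-\sum_kc_k\int\kappa_k'\phi(\z_k)+O(S^{1+\eta/8})$, and Lemma \ref{Geo} finishes the proof.\eop

\section{Residual Vorticity}\label{S4}
The residual $\xi$ may be larger than $\zeta_0$ in $L^1$, but it is weakly small. We erase it in small cells and thereby prove $(\mathrm E_{n+1})$ with $C_1=20(C_3+2)$.

\subsection{Decomposition Of The Residual.}
Let $\chi_Q\ge0$, $Q\in\sigma^{-1}\mathbb Z^2$, be a partition of unity with $\supp\chi_Q\subset B(Q,1/\sigma)$ and $|\nabla\chi_Q|\le C\sigma$. Only the at most $C\sigma^2$ cells that meet $B_5$ matter. Put
\[
a_Q=\chi_Q\xi-\cP_{B(Q,1/\sigma)}(\chi_Q\xi),\qquad\mu_Q=\sigma^{-2}+\|a_Q\|_1/S .
\]
By \eqref{xi}, each projection is bounded by $C\sigma^3\delta S=C\theta S$. Hence $\sum\mu_Q\le C$. The projections are left passive.

Sort the cells into $400$ classes according to $\sigma Q$ modulo $20$. The classes are switched on one after another, each for a time $\sigma^{-2\eta}$. For large $\sigma$ this fits into $[\frac14,\frac12]$. When the class of $Q$ is switched on, split the transported $a_Q$ as $a_Q'+a_Q''$ by Lemma \ref{A3}. Apply Lemma \ref{Cl} to $a'_Q$ with center $Q$ and
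\[
\text{radius }2/\sigma,\qquad\text{duration }\sigma^{-2\eta},\qquad\text{size }m_Q=\sigma^2\mu_QS\in[S,C\sigma^2S].
\]
Call the output $\zeta_Q$. The function $a_Q''$ and the final value of $\zeta_Q$ become passive.

\subsection{Estimates On The Small Cells.}
We claim that on $[\frac14,\frac12]$ each workspace stays in $B(Q,5/\sigma)$, and
\begin{equation}\label{cells}
\supp\zp\subset B_7,\qquad\|\zp\|_\infty\le3S^\eta,\qquad\|\zp\|_1\le(C_3+1)S,\qquad\sum_{Q\text{ active}}\|\zeta_Q\|_*\le S .
\end{equation}
Suppose that this holds up to some time. Then $\|\zeta\|_*\le C_1S$, so
\[
\iint|a_Q||u|\,dx\,dt\le C\big(S^\eta\|a_Q\|_1+S\|a_Q\|_\infty\big)\le CS^{1+\eta}.
\]
Therefore $\|a_Q''\|_1\lesssim S^{1+\eta}$, and $a_Q'$ satisfies \eqref{task}. Workspaces of the same class are at least $10/\sigma$ apart. So the other active cells contribute $O(S)$ to the ambient field of $\zeta_Q$ and to its gradient. On the workspace, this field and its $\alpha$-seminorm are thus at most $CS^\eta$, while \eqref{adm} allows $\sigma^\eta S^\eta$. Hence the input is admissible for large $\sigma$, and the centers move by at most $CS^\eta$.

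Since $S\le S_0$ and $S\le m_Q$, we have $\Phi(m_Q)\le2S^\gamma(m_Q/S)^{1/2}$. Summing \eqref{Cl1} over all $Q$ gives
\begin{equation}\label{gain}
\begin{gathered}
\sum_Q\|\zeta_Q\|_*\le C\sigma^{3\eta-1}S,\qquad\sum_Q\|\zeta_Q\|_\cX^2\le C\sigma^{2s-2+4\eta}S^{2\gamma},\\
\sum_{\text{kicks}}\|g\|_{**}\le C\sigma^{2\eta-2}2^{-n}S .
\end{gathered}
\end{equation}
The three powers of $\sigma$ are negative. Fix $\sigma$ so large that the three prefactors are at most $\frac16$. The final values of the $\zeta_Q$ are $O(S^{1+\eta/2})$ by \eqref{Cl2}, and $|u|\lesssim S^\eta$ on $B_7\setminus B_6$. For small $\theta$ and $S_0$ this proves \eqref{cells}.

By Lemma \ref{A1}(iii), the $\cX$ inner products of distinct active cells are $O(S^2)$, and $\|\zp\|_\cX\lesssim S^{1/2}$. Together with \eqref{gain}, this gives $\|\zeta\|_\cX\le S^\gamma$ on $[\frac14,\frac12]$.

\subsection{Decay Of The Residual.}
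At time $\frac12$ we are left with a function $\xi'$ supported in $B_7$, with $\|\xi'\|_1\le C\theta S$ and $\|\xi'\|_\infty\le3S^\eta$. Its moments are much smaller. Indeed, they vanish at time $0$, and for each of the four polynomials $\varpi$ spanning $\Pi$,
\[
\Big|\frac d{dt}\int\varpi\zeta\Big|=\Big|\int\nabla\varpi\cdot v\,\zeta\Big|\le CS^\eta\|\zeta\|_*\le CS^{1+\eta}.
\]
Thus $\|\cP_{B_1}\xi'\|_\infty\le CS^{1+\eta}$. Leave this function passive, and apply Lemma \ref{Cl} to $\xi'-\cP_{B_1}\xi'$ with center $0$, radius $8$, duration $\theta^{2\eta}$ and size $\theta S$.

Conditions \eqref{task} and \eqref{adm} allow the $L^1$ norm $\theta^{1-2\eta}S$, and the amplitude and seminorm $\theta^{-\eta}S^\eta$. They hold for small $\theta$. The workspace stays in $B_{17}$, and $|u|\lesssim S^\eta$ on $B_{20}\setminus B_{18}$. Afterwards everything is passive until time $1$, so all supports stay in $B_{20}$. On $[\frac12,1]$ we obtain
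\begin{gather*}
\|\zeta\|_*\le C\theta^{1-2\eta}S+CS^{1+\eta},\qquad\|\zeta\|_\cX\le C\theta^{\gamma-2\eta}S^\gamma+CS^{1+\eta},\\
\sum_{\text{kicks}}\|g\|_{**}\le C\theta^{1-2\eta}2^{-n}S,\qquad\|\zeta(1)\|_\infty\le C\theta^{1-2\eta}S^{1+\eta/2}+CS^{1+\eta}.
\end{gather*}
Fix $\theta$ with $C\theta^{\gamma-2\eta}\le\frac16$, and then fix $S_0$. The three stages together cost at most $2^{-n-1}S$, and \eqref{Ea}, \eqref{Eb} and \eqref{Ed} hold.

Every decision above uses only the past of $u$. The number of calls to $(\mathrm E_n)$ is bounded above, and their sizes are bounded below, in terms of $n$ and a lower bound for $S$. This proves $(\mathrm E_{n+1})$, and Lemma \ref{It} follows.\eop

\section{Proof Of Main Theorems}\label{S5}

\subsection{Passage To The Limit And Proof Of Theorem \ref{T2}.}
We now take for $u$ the actual velocity on $\T^2$, lifted to $\R^2$. Compactly supported vorticities are periodized. For supports in a fixed ball, periodization is bounded from $\cX$ to $H^{s-1}(\T^2)$. The periodic Biot--Savart kernel differs from $K$ by a function that is smooth on $B_{3/4}$.

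By Yudovich's theorem \cite{Yu}, every bounded mean-free vorticity generates a unique global solution with bounded vorticity. Its velocity is log-Lipschitz and transports the vorticity. We feed this velocity to the procedures until one of them calls for a kick, add the kick to the vorticity, and restart. Decisions depend only on the past, and the number of kicks is bounded. So this defines a flow that solves \eqref{E} except at finitely many times.

\begin{Lemma}\label{Lim}
Let $u_n$ be such flows on $[0,T]$, with $u_n(0-)=u_0$ and $\sup_{n,t}\|u_n(t)\|_{H^s}<\infty$. Suppose that the sum of the $(C^2)^*$ norms of the jumps of $\curl u_n$ tends to zero. Then a subsequence converges in $H^{s'}$, uniformly in $t$ and for every $s'<s$, to a weak solution $u\in C([0,T];H^{s'})$ with $u(0)=u_0$.
\end{Lemma}

\pf Let $\mathbb P$ be the Leray projector. Uniformly in $t$,
\[
u_n(t)-u_0+\int_0^t\mathbb P\dive(u_n\otimes u_n)\,dt'\to0\quad\text{in }H^{-4}.
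\]
The integrals are uniformly Lipschitz in $t$ with values in $H^{-4}$. The Arzel\`a--Ascoli theorem gives uniform convergence of a subsequence in $H^{-5}$ to a continuous limit. Interpolation improves this to $H^{s'}$. In particular $u_n\otimes u_n\to u\otimes u$ in $L^1$.\eop

The ranges of $s$ in both theorems are open on the right, so the loss from $s$ to $s'$ is harmless. We may also assume $s>\frac12$.

\medskip\noindent{\bf Proof Of Theorem \ref{T2}.}
Let $\omega_0=\curl u_0$. Choose an atom $a$ of $B_{1/100}$ such that the velocity of $\omega_0+a$ has larger energy than $u_0$. A large multiple of any nonzero atom will do. Write $\omega_0=(\omega_0+a)-a$ and leave $\omega_0+a$ passive. Apply $(\mathrm E_n)$ to $-a$, with radius $\frac1{100}$, a small duration $T$, and size $S=10^4\|a\|_1T$.

By \eqref{Ea}, the seminorm of the ambient field and $\|u_n\|_{L^1(\T^2)}$ are bounded independently of $T$ and $n$. Since $S^\eta/T\to\infty$ as $T\to0$, conditions \eqref{task} and \eqref{adm} hold for small $T$. At time $T$ we have $\|\zeta\|_\infty\le CT^{\eta/2}$. The passive part is bounded, and it differs from $\omega_0+a$ by at most $CT$ in $(C^1)^*$. So for a fixed small $T$, the energy of $u_n(T)$ exceeds that of $u_0$ by an amount independent of $n$. After time $T$ we make no kicks. By \eqref{Eb} and \eqref{Ec}, Lemma \ref{Lim} applies on $[0,1]$.\eop

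\subsection{Proof Of Theorem \ref{T1}.}\label{S52}
Let $\frac12<s<2-\sqrt2$. For $\gamma=\gamma_s$ and $\nu=2-2s$, the inequality
\begin{equation}\label{nu}
2s<4\gamma+\nu(1-2\gamma)
\end{equation}
is equivalent to $s^2-4s+2>0$, which holds. Fix $\gamma\in(0,\gamma_s)$ and a rational $\nu\in(0,2-2s)$ satisfying \eqref{nu}. Let $\Lambda$ be a large integer for which $N=\Lambda^\nu$ and $R=2\Lambda^{2-\nu}$ are integers. For a small $\Gamma_0>0$ put
\[
\ell_k=\frac{\Lambda^{-k}}{100},\quad\varrho_k=\frac{\ell_{k+1}}{100},\quad T_k=(2R)^{-k},\quad\Gamma_k=\frac{\Gamma_0}{(NR)^k},\quad\Omega_k=\frac{\Gamma_k}{\ell_k^2}=10^4\,2^{-k}\Gamma_0 .
\]
The temporal parameter $R$ has been chosen just large enough to make $\sum\Omega_k$ finite. In this subsection the constants in $\lesssim$ may depend on $\Lambda$, but not on $k$, $n$ or $\Gamma_0$.

\medskip\noindent\emph{Step 1: the geometry.}
The only node of level $0$ is the origin. A node $p$ of level $k$ has the $N$ children $p+(j\ell_k/(10N),0)$, $0\le j<N$, of level $k+1$. Nodes of different levels are regarded as distinct. For large $\Lambda$, the nodes of level $k$ are at least $100\ell_k$ apart, and their descendants stay within $\ell_k/9$ of them. Let $\mathcal C$ be the closure of the set of all nodes, viewed also as a subset of the $x_1$-axis. Put
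\[
\vartheta_0(x)=\chi(x)\,\frac{x_2}{\max\{|x_2|,\dist(x_1,\mathcal C)\}},
\]
where $\chi$ is smooth, radial, supported in $B_{1/4}$ and equal to $1$ on $B_{1/5}$. This function is bounded and odd in $x_2$. It equals $1$ on
\[
\mathcal W=\{\dist(x_1,\mathcal C)<x_2<\tfrac1{10}\}.
\]
We have $|\nabla\vartheta_0|\le C/\dist(x,\mathcal C)$. The $\ell_k$-neighborhood of $\mathcal C$ has area $\lesssim\ell_k^{2-\nu}$, and $\mathcal C$ has zero length. Hence $\vartheta_0\in W^{1,q}$ for some $q\in(2s,2-\nu)$. Then $\|\vartheta_0(\cdot+y)-\vartheta_0\|_2^2\lesssim|y|^q$, so $\vartheta_0\in H^s(\T^2)$.

For $p$ of level $k$ put $y_p=p+(0,\ell_k)$, and let
\[
G_p=\bigcup_{p'\text{ child of }p}[y_p,y_{p'}]+B_{\varrho_k}\ \subset B(y_p,2\ell_k).
\]
This set is star-shaped about $y_p$. On the segment $[y_p,y_{p'}]$ we have $x_2\ge\ell_{k+1}$ and $|x_1-p_1'|\le x_2/10$. Therefore
\begin{equation}\label{inW}
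G_p+B_{10\varrho_k}\subset\mathcal W .
\end{equation}
Let $p(t)$ be the fluid trajectory that starts at $p$. We denote by $y_p(t)$ and $G_p(t)$ the translates of $y_p$ and $G_p$ by $p(t)-p$.

\medskip\noindent\emph{Step 2: the pump.}
Fix $n$. The vorticity $\omega_n$ is the sum of functions $f_p$, one for each node of level at most $n$, and of their odd reflections in $x_2$. Every jump is accompanied by its odd reflection. By uniqueness this symmetry is preserved, so $p(t)$ stays on the axis. Initially all $f_p$ vanish.

We define routines $\mathcal R_k$ of duration $2RT_k$, which act at all nodes $p$ of level $k$ simultaneously. The routine $\mathcal R_n$ creates
\[
f_p=\Gamma_n\,\cP_{B(y_p(t),\varrho_n/4)}\,\delta_{p(t)}
\]
by a jump, and then waits. For $k<n$, the routine $\mathcal R_k$ repeats the following cycle $R$ times.

\begin{itemize}
\item[(a)] Run $\mathcal R_{k+1}$, which takes the time $T_k$. Meanwhile $f_p$ is passive.
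\item[(b)] Add to $f_p$ the functions $f_{p'}$ of its children, and reset those to zero. Put $b=\cP_{B(y_p(t),\varrho_k/4)}f_p$. Apply Lemma \ref{Cl}, with this $n$ and this $b$, to the atom $f_p-b$. The center is $y_p(t)$, the radius $2\ell_k$, the duration $T_k$, and the size $m_k=C_\Lambda\Omega_kT_k$. The star-shaped set is $G_p(t)$ and $r=1/(200\Lambda)$. If $\zeta_p$ is the output, put $f_p=b+\zeta_p$, and call $p$ \emph{active} during this time.
\end{itemize}
At most one level is active at any time, and then all deeper $f_p$ vanish. At the end of $\mathcal R_k$ we have $\int f_p=NR\,\Gamma_{k+1}=\Gamma_k$. We run $\mathcal R_0$ once, on the interval $[0,2R]$.

\medskip\noindent\emph{Step 3: the pump is admissible.}
We claim the following for small $\Gamma_0$ and every node $p$ of level $k$.
\begin{itemize}
\item[(H1)] If $p$ is active, its workspace lies in $G_p(t)+B_{2\varrho_k}$. Otherwise $\supp f_p\subset B(y_p(t),\varrho_k)$.
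\item[(H2)] $\big|\int(x-p(t))f_p\big|\le\Gamma_k\ell_k$ and $\big|\int|x-p(t)|^2f_p\big|\le\Gamma_k\ell_k^2$.
\item[(H3)] Distances between nodes differ from their initial values by at most one percent.
\end{itemize}
We assume these statements up to some time and improve them.

By (H2) and $0\le\int f_p\le\Gamma_k$, each projection in Step 2 is bounded by $C_\Lambda'\Omega_k$, where $C_\Lambda'\ge1$ depends only on $\Lambda$. Take $C_\Lambda=100C'_\Lambda$. If all inactive $f_p$ of each level $k$ are bounded by $3C'_\Lambda\Omega_k$, the next tasks satisfy \eqref{task}. For small $\Gamma_0$, \eqref{Cl2} then returns the same bound. So each $f_p$ is the sum of a function of amplitude $\lesssim\Omega_k$ and, if $p$ is active, of a function $\zeta_p$ with $\|\zeta_p\|_*\lesssim\Omega_k\ell_k^{2+\alpha}$.

Let $\bar f_p$ be a radial mollification of $f_p$ at scale $\varrho_k$. Let $\bar u_n$ be the velocity generated by all the $\bar f_p$ and their odd reflections. For $j=0,1$,
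\[
|\nabla^jK*\bar f_p(x)|\lesssim\Omega_k\ell_k^2\big(\ell_k+|x-p(t)|\big)^{-1-j}.
\]
The nodes of level $k$ are $\ell_k$-separated points of a line, and $N^k\ell_k\le1$. Summing over nodes and levels, we get
\begin{equation}\label{Lip}
\|\bar u_n(t)\|_{W^{1,\infty}}\lesssim\sum_k\Omega_k\lesssim\Gamma_0 .
\end{equation}
By the mean value property, $K*(f_p-\bar f_p)$ is supported within distance $\varrho_k$ of $\supp f_p$. The difference $u_n-\bar u_n$ is the sum of these fields and their reflections. For the nodes that are active or have $f_p\ne0$, the $\varrho_k$-neighborhoods of the sets in (H1) are pairwise disjoint and avoid the axis. Consequently $\dot p=\bar u_n(p(t))$, and \eqref{Lip} improves (H3).

On the set in (H1) we have $u_n-K*f_p=\bar u_n-K*\bar f_p$. This field has Lipschitz constant $\lesssim\Gamma_0$ and differs there from $\dot p$ by $\lesssim\Gamma_0\ell_k$. The bounded part of $f_p$ generates a field of size $\lesssim\Gamma_0\ell_k$ and seminorm $\lesssim\Gamma_0\ell_k^\eta$. Since $m_k^\eta/T_k\ge\Gamma_0^\eta$, condition \eqref{adm} holds for small $\Gamma_0$. Moreover, the center of an active node and the support of an inactive $f_p$ move relative to $p(t)$ with speed $\lesssim\Gamma_0\ell_k$. After each cleaning, $f_p$ is supported within $\varrho_k/2$ of the center, by \eqref{Cl2}. This improves (H1).

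Finally, divide the two moments in (H2) by $\ell_k$ and $\ell_k^2$. A child lies within $\ell_k/8$ of $p(t)$. Adding it changes either quotient by at most $(\frac18+\frac1\Lambda)\Gamma_{k+1}$, so the $NR$ additions contribute at most $\Gamma_k/4$. Between additions, Lemma \ref{A1}(iv) and the previous paragraph show that the quotients change at a rate $\lesssim\Gamma_0\Gamma_k$. At level $n$ they start from zero. This improves (H2), and the claim follows.

\medskip\noindent\emph{Step 4: uniform bounds.}
The bounded parts of the $f_p$ are uniformly bounded in $L^\infty$. Suppose that level $k$ is active. We may assume $m_k\le\min\{S_0,m_*\}$. Then \eqref{Cl1} and \eqref{nu} give, for large $\Lambda$,
\[
\sum_p\|\zeta_p\|_\cX^2\lesssim N^k\ell_k^{4-2s}T_k^{2\gamma-2}\lesssim\big(16\,\Lambda^{2s-4\gamma-\nu(1-2\gamma)}\big)^k\le1 .
\]
By Lemma \ref{A1}(iii), the cross terms add up to $\lesssim N^k\Omega_k^2\ell_k^{4-2s}\lesssim1$. Hence $u_n$ is bounded in $L_t^\infty H^s$, uniformly in $n$.

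At level $k$ there are $N^kR^{k+1}$ cleanings, each of cost $\lesssim2^{-n}\Gamma_k\ell_k^2$. Their total cost over all levels is $\lesssim2^{-n}$. At level $n$ there are $(NR)^n$ creations. Each of them, taken with its reflection, has $(C^1)^*$ norm $\lesssim\Gamma_n\ell_n$. Their total is $\lesssim\ell_n$. Thus Lemma \ref{Lim} applies, with $u_0=0$.

\medskip\noindent\emph{Step 5: the third component.}
Let $\Psi_t$ be the flow of $\bar u_n$, and put $\vartheta_n(t)=\vartheta_0\circ\Psi_t^{-1}$. By \eqref{Lip}, the map $\Psi_t-\mathrm{id}$ has Lipschitz constant $\lesssim\Gamma_0$. So $\vartheta_n(t)$ is uniformly bounded in $L^\infty\cap W^{1,q}$, and hence in $H^s$.

By \eqref{inW}, $\vartheta_n=1$ on $G_p(t)+B_{4\varrho_k}$, and by symmetry $\vartheta_n=-1$ on its reflection. Thus $\vartheta_n$ is locally constant near the support of $u_n-\bar u_n$. It follows that
\[
\partial_t\vartheta_n+\dive(u_n\vartheta_n)=0,\qquad\int_{\T^2}\vartheta_n\omega_n=2\sum_p\int f_p .
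\]
The last quantity equals $2\Gamma_0$ at time $2R$.

The functions $\vartheta_n$ are uniformly Lipschitz in $t$ with values in $H^{-1}$. So, along a subsequence, $(u_n,\vartheta_n)$ converges to some $(u,\vartheta)$ in $H^{s'}$, uniformly in $t$, for every $s'\in[\frac12,s)$. The limit is continuous in $H^{s'}$, the field $u$ solves the planar Euler equations, and $\partial_t\vartheta+\dive(u\vartheta)=0$. Hence $\mathbf u=(u_1,u_2,\vartheta)(t,x_1,x_2)$ is a weak solution on $\T^3$.

For fields of this form, $\curl\mathbf u=(\partial_2\vartheta,-\partial_1\vartheta,\curl u)$, and therefore $\mathcal H(\mathbf u)=2\langle\vartheta,\curl u\rangle$. Since $\mathcal H$ is continuous on $H^{1/2}$,
\[
\mathcal H(\mathbf u(0))=0,\qquad\mathcal H(\mathbf u(2R))=4\Gamma_0>0 .
\]
The rescaled solution $2R\,\mathbf u(2Rt,x)$ proves Theorem \ref{T1}.\eop

\section{Appendix}
We collect here the auxiliary results used above.

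\begin{Lemma}\label{Geo}
(Geometric lemma) There is an absolute constant $C_*$ with the following property. For every $\delta>0$ there are smooth closed curves $\z_1,\dots,\z_J$, parametrized by arclength, whose curvatures $\kappa_k$ are not constant but equal a positive constant near the parameter $0$. The curves and their osculating circles at $0$ lie in $B_3$. For every atom $f$ of $B_1$ there are $c_k\ge0$ such that, for all Lipschitz $\phi$,
\[
\sum_kc_k\int_0^{\mathsf l_k}|\kappa_k'|\le C_*\|f\|_1,\qquad\Big|\int f\phi-\sum_kc_k\int_0^{\mathsf l_k}\kappa_k'\,\phi(\z_k)\Big|\le\delta\|f\|_1\|\nabla\phi\|_\infty .
\]
\end{Lemma}

\pf Let $\mathcal Q$ be the set of measures $\delta_{y_1}-\delta_{y_2}+\delta_{y_3}-\delta_{y_4}$, where $y_1,\dots,y_4$ are the consecutive vertices of a nondegenerate rectangle in $[-1,1]^2$. Note that $\mathcal Q=-\mathcal Q$.

Let $\phi$ be continuous, with $|\int\phi\,d\mu|\le1$ for all $\mu\in\mathcal Q$. Rectangles parallel to the axes show that $\phi=\phi_1(x_1)+\phi_2(x_2)+O(1)$, with $\phi_1,\phi_2$ continuous. The square with vertices $(x\pm h,0)$ and $(x,\pm h)$ gives
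\[
\phi_1(x+h)-2\phi_1(x)+\phi_1(x-h)=\phi_2(h)-2\phi_2(0)+\phi_2(-h)+O(1).
\]
So all third differences of $\phi_1$ are $O(1)$, and the same holds for $\phi_2$. Whitney's theorem \cite{Wh} states that the uniform distance from a continuous function on an interval to the polynomials of degree at most two is bounded by an absolute constant times the supremum of its third differences. Thus $\phi_1$ and $\phi_2$ are within $O(1)$ of such polynomials. Taking $x=0$ and $h=1$ shows that their quadratic coefficients differ by $O(1)$. Hence $\phi$ is within an absolute constant $C$ of $\Pi$, and $|\int f\phi|\le C\|f\|_1$.

By the Hahn--Banach theorem, $f/(C\|f\|_1)$ lies in the weak-$*$ closed convex hull of $\mathcal Q$. On bounded sets of mean-free measures on the square, the weak-$*$ topology is given by the norm dual to $\|\nabla\phi\|_\infty$, and $\mathcal Q$ is totally bounded in this norm. So, up to an arbitrarily small error, it suffices to use convex combinations of a finite subset of $\mathcal Q$ that does not depend on $f$.

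Given a rectangle, replace two opposite sides by outward semicircles of curvature $\kappa_0$, and orient the resulting stadium counterclockwise. The stadium and both full circles lie in $B_2$. The measure $\kappa'\,d\varsigma/\kappa_0$ is one of the two elements of $\mathcal Q$ belonging to this rectangle. Replacing the other pair of sides gives the other one. Put the parameter $0$ in the middle of a semicircle and mollify $\kappa$. The new curvature is still periodic with half the length as period, and has integral $\pi$ over that period. So the new curve is closed. It converges to the stadium as the mollification is removed, and $\int|\kappa'|\le4\kappa_0$. The lemma follows with $C_*=4C$.\eop

\begin{Lemma}\label{A1}
Let $f,g$ be bounded and compactly supported, and mean-free whenever $\|\cdot\|_*$ appears.

(i) If $f$ is supported in a ball of radius $r$, then
\[
\|K*f\|_\infty\le Cr\|f\|_\infty,\qquad[K*f]_\alpha\le Cr^\eta\|f\|_\infty,\qquad\|f\|_*\le r^\alpha\|f\|_1 .
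\]

(ii) One has $|\int f\phi|\le[\phi]_{\alpha,\supp f}\|f\|_*$, and $\|K*f\|_{L^1(B)}\le Cr^\eta\|f\|_*$ for every ball $B$ of radius $r$. If $\bar f$ is a radial mollification of $f$ at scale $\lambda\ge0$, then for $j=0,1$
\[
|\nabla^jK*\bar f(x)|\le C\big(\lambda+\dist(x,\supp f)\big)^{-1-j-\alpha}\|f\|_* .
\]

(iii) One has $\|f\|_\cX\le C\|f\|_1^{1-s/2}\|f\|_\infty^{s/2}$. If the supports of $f$ and $g$ are at distance $d$, then $|\langle f,g\rangle_\cX|\le Cd^{-2s-2\alpha}\|f\|_*\|g\|_*$.

(iv) For $\varpi\in\Pi$ one has $\int\nabla\varpi\cdot(K*f)\,f=0$.

(v) If $Z\subset B(y,\lambda)$ fills at least half of this ball, then
\[
\|\cP_Zf\|_\infty\le C\lambda^{-2}\max_{\varpi\in\{1,x_1,x_2,|x|^2\}}\Big|\int\varpi\Big(\frac{x-y}\lambda\Big)f\Big|,
\]
with an absolute constant. Here $f$ may also be a measure.
\end{Lemma}

\pf Part (i) is the standard log-Lipschitz estimate, rescaled, together with the definition of $\|\cdot\|_*$. The first bound in (ii) holds because H\"older functions extend with the same seminorm. The second follows from (i) by duality. The third follows from the first, applied to the mollified kernel.

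For (iii), use $\int|f(y)||x-y|^{-2s}dy\le C\|f\|_1^{1-s}\|f\|_\infty^s$. For the inner product, replace $|x|^{-2s}$ by a smooth truncation at scale $d$ and apply the definition of $\|\cdot\|_*$ in each variable. Part (iv) follows by symmetrization from $(\nabla\varpi(x)-\nabla\varpi(y))\cdot K(x-y)=0$.

For (v), rescale to $B_1$. By compactness of the unit sphere of $\Pi$, there is $c>0$ such that each of its elements exceeds $c$ in modulus on three quarters of $B_1$. So the Gram matrices of $\Pi$ on the sets $Z$ are uniformly positive.\eop

\begin{Lemma}\label{A2}
(Subdivision of atoms) Let $G\subset B_2$ be star-shaped about $0$, let $\xi$ be an atom supported in $G$, and let $\lambda\le1$. Then $\xi$ is a sum of at most $C\lambda^{-3}$ atoms $a_i$ of balls $B(y_i,2\lambda)$, with $y_i\in G$ and $\sum|a_i|\le|\xi|+C\lambda^{-5}\|\xi\|_1$.
\end{Lemma}

\pf Cut $\xi$ into at most $C\lambda^{-2}$ pieces $f$ carried by disjoint sets, each supported in a ball $B(y,\lambda)$ with $y\in G$. On the segment from $y$ to $0$ choose points $y=y^0,\dots,y^N=0$ with steps at most $\lambda$ and $N\le C/\lambda$. Put $f^j=\cP_{B(y^j,\lambda)}f$, so that $\|f^j\|_\infty\le C\lambda^{-4}\|f\|_1$. The functions $f-f^0$ and $f^j-f^{j+1}$ are atoms of the required kind. The remaining terms $f^N$ add up to $\cP_{B_\lambda}\xi=0$.\eop

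\begin{Lemma}\label{A3}
(Transport of atoms) Let $a$ be passive, let $a(t_0)$ be an atom of $B(y,\lambda/2)$, and put $d=\int_{t_0}^t\int|a||u|$. Then $a(t)=a'+a''$, where $a'$ is an atom of $B(y,\lambda)$ and
\[
\|a''\|_1\le Cd/\lambda,\qquad|a'|+|a''|\le|a(t)|+C\lambda^{-3}d\,1_{B(y,\lambda)} .
\]
\end{Lemma}

\pf Let $0\le\chi\le1$ equal $1$ on $B(y,\lambda/2)$ and vanish outside $B(y,\lambda)$, with $|\nabla\chi|\le C/\lambda$. Put $a'=\chi a(t)-\cP_{B(y,\lambda)}(\chi a(t))$. For Lipschitz $\phi$, both $\int\phi a$ and $\int\phi|a|$ change by at most $\|\nabla\phi\|_\infty d$ between $t_0$ and $t$. Apply this to $\int\chi\,\varpi(\frac{x-y}\lambda)\,a$ and to $\int(1-\chi)|a|$, which vanish at $t_0$, and use Lemma \ref{A1}(v).\eop

\end{document}
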